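\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Mp}{\mathcal M_p}
\newcommand{\wh}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Spectral Multipliers Beyond Periodic Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a first order elliptic operator with curved cospheres on a compact manifold of dimension $d$, and let $1<p<2(d-1)/(d+1)$. Denson characterized the compactly supported functions $m$ for which the operators $m(P/R)$ are uniformly bounded on $L^p$, assuming that the spectrum of $P$ lies in an arithmetic progression. We replace this assumption by a polynomial bound on the spreading of waves, and drop the restriction on the support. The result covers every operator with periodic Hamiltonian flow, including $\sqrt{-\Delta}$ on the sphere, and $\sqrt{-\Delta}$ on every irreducible compact symmetric space. In negative curvature the characterization is false. On compact hyperbolic manifolds we find the correct necessary and sufficient condition, using a fourth moment estimate for sums over geodesics of logarithmic length.
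\end{abstract}
\maketitle

\section{Introduction}

Consider a compact connected manifold $M$ of dimension $d$ without boundary, and a classical, elliptic, self-adjoint pseudodifferential operator $P\ge0$ of order one on $M$. We always assume that the cospheres of its principal symbol have non-vanishing Gaussian curvature. The model is $P=\sqrt{-\Delta}$. We ask for which functions $m:[0,\infty)\to\mathbb C$ the quantity
\[
\Mp(m)=\sup\nolimits_{R>0}\|m(P/R)\|_{L^p(M)\to L^p(M)}
\]
is finite. Denson \cite[Theorem 5]{De} answered this in the range
\begin{equation}\label{range}
1<p<2(d-1)/(d+1),
\end{equation}
for $m$ compactly supported in $(0,\infty)$, when the eigenvalues of $P$ lie in an arithmetic progression. That hypothesis excludes $\sqrt{-\Delta}$ even on the sphere, and in \cite[\S1.4]{De} the question for $\sqrt{-\Delta}$ is recorded as open on every manifold except the torus. We answer it on spheres, Zoll manifolds, irreducible compact symmetric spaces and hyperbolic manifolds. In the last case the answer differs from the Euclidean one.

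\subsection{Statement of Main Results}
Unless we say otherwise, $p$ satisfies \eqref{range}, so $d\ge4$. Put
\[
\sigma=1/p-1/2,\qquad \alpha=(d-1)\sigma,\qquad q=p'.
\]
Then \eqref{range} says that $1/(d-1)<\sigma<1/2$. All multipliers are bounded and \emph{regulated}, that is, equal at each point to the limit of their averages over shrinking intervals. Fix $\chi\in C_c^\infty(1/2,2)$ with $\sum_j\chi(2^{-j}\lambda)=1$ for $\lambda>0$, and put $m_s(\lambda)=\chi(\lambda)m(s\lambda)$. For $m$ supported in $[1/2,2]$, let $\wh m(t)=\frac1{2\pi}\int m(\lambda)e^{-it\lambda}d\lambda$, and define
\begin{align*}
C_p(m)&=\|\jb t^\alpha\wh m\|_{L^p(\RR)},\\
H_p(m)&=\sup_{R\ge1}\ \inf_{\wh m=g_0+g_1}\Big(\|\jb t^\alpha e^{|t|/R}g_0\|_{L^p(\RR)}+R^{d\sigma}\|g_1\|_{L^2(\RR)}\Big).
\end{align*}
The first quantity is equivalent to the one in \cite{De}. H\"older's inequality on $[-R,R]$ shows that $C_p(m)\lesssim H_p(m)$.

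\begin{theorem}\label{main}
Let $M$ be a compact Riemannian manifold, let $P=\sqrt{-\Delta}$, and suppose $1<p<2(d-1)/(d+1)$.
\begin{enumerate}
\item[(a)] If the geodesic flow is periodic, or if $M$ is a symmetric space of rank at most $(d-1)/2$, then
\[ \Mp(m)\sim\sup\nolimits_{s>0}C_p(m_s). \]
\item[(b)] If $M$ has constant curvature $-1$, then
\[ \Mp(m)\sim\sup\nolimits_{s>0}H_p(m_s). \]
The upper bound holds whenever the sectional curvature is nonpositive.
\end{enumerate}
\end{theorem}

\begin{remark}
The rank condition holds for every symmetric space of compact type, except those covered by a product of two-spheres.
\end{remark}

\begin{remark}
For $m(\lambda)=\chi(\lambda)e^{iL\lambda}$ with $L$ large, $C_p(m)\sim L^{(d-1)\sigma}$, whereas $H_p(m)\sim(L/\log L)^{d\sigma}$. For the upper bound, take $g_0=0$ if $R\le CL/\log L$, and $g_0=\wh m1_{|t|\le L+R}$ otherwise. The lower bound follows from \eqref{tail} below.
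\end{remark}

Part (a) is a case of a general theorem. Fix a real $\beta\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/2,2]$, and put $U_R(t)=e^{itP}\beta(P/R)$. For $T\ge1$, let $W(T)$ be the least constant such that
\begin{equation}\label{Wdef}
\|U_R(t)f\|_{L^1}\le(W(T)\rho)^{1/2}\|f\|_{L^2}
\end{equation}
whenever $|t|\le T$, $R\ge1$, and $f$ is supported in a ball of radius $\rho\ge1/R$. One may think of $W(T)$ as the area of a wave front at time $T$.

\begin{theorem}\label{general}
Suppose $W(T)\lesssim T^\kappa$, where $\kappa\ge0$ and $(d-\kappa)\sigma>1/2$. Then
\[ \Mp(m)\sim\sup\nolimits_{s>0}C_p(m_s). \]
If $\kappa\le(d+1)/2$, this holds throughout the range \eqref{range}.
\end{theorem}

\begin{prop}\label{spread}
\begin{enumerate}
\item[(i)] If the Hamiltonian flow of the principal symbol is periodic, then $W(T)\lesssim T$.
\item[(ii)] For $\sqrt{-\Delta}$ on a compact symmetric space of rank $r$, $W(T)\lesssim_\epsilon T^{r+1+\epsilon}$ for all $\epsilon>0$.
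\item[(iii)] For $\sqrt{-\Delta}$ in nonpositive curvature, $W(T)\lesssim e^{bT}$ for some $b>0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(a)]
We may take $\kappa=(d+1)/2+\epsilon$. Since $(d-1)\sigma>1$, Theorem \ref{general} applies for small $\epsilon$.
\end{proof}

If the spectrum lies in an arithmetic progression, then some $e^{i\Pi P}$ with $\Pi>0$ is a scalar, so the flow is periodic. Thus Theorem \ref{general} contains Denson's theorem.

\subsection{Applications to Eigenfunction Expansions}
The uniform boundedness principle and the density of finite sums of eigenfunctions give the following.

\begin{corollary}
In each case of Theorems \ref{main} and \ref{general}, $m(P/R)f\to f$ in $L^p$ as $R\to\infty$ for every $f\in L^p(M)$ if and only if $\lim_{\lambda\to0}m(\lambda)=1$ and the supremum over $s$ in the theorem is finite.
\end{corollary}

\subsection{Transference and Its Limits}
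Heo, Nazarov and Seeger \cite{HNS} proved that $\|m(|D|)\|_{L^p(\RR^d)\to L^p(\RR^d)}\sim\sup_sC_p(m_s)$ in the range \eqref{range}. So under the hypotheses of Theorem \ref{general},
\begin{equation}\label{transf}
\Mp(m)\sim\|m(|D|)\|_{L^p(\RR^d)\to L^p(\RR^d)}.
\end{equation}
Some restriction on the growth of wave fronts is necessary for this. Let $J_t(x,\omega)$ be the $(d-1)$-dimensional Jacobian of $\omega\mapsto\exp_x(t\omega)$ on the unit sphere $S_xM$.

\begin{theorem}\label{jacobi}
Let $P=\sqrt{-\Delta}$, and allow any $d\ge2$ and $1\le p<2$. If \eqref{transf} holds for smooth $m$ supported in $[1/2,2]$, then
\[
\sup_x\int_{S_xM}\big(J_t(x,\omega)/t^{d-1}\big)^{1-p/2}\,d\omega\lesssim1\qquad(t\ge1).
\]
In particular \eqref{transf} fails in negative curvature, and on locally symmetric spaces of noncompact type, where $J_t$ grows exponentially.
\end{theorem}

\subsection{Related Results}
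The closest work is \cite{De}, which builds on \cite{HNS} and on the local smoothing theorem of Lee and Seeger \cite{LS}. For spectra in an arithmetic progression, the removal of the support restriction was announced in \cite[Remark 4]{De}, and we claim no priority for that case.

On every compact manifold, Kim \cite{Ki2} proved that a uniform bound for $m_s$ in the Besov space $B^{d\sigma}_{2,p}$ is sufficient when $1<p<2(d+1)/(d+3)$. By Theorem \ref{main}(b) and \eqref{tail}, this $L^2$ smoothness is necessary up to logarithms on hyperbolic manifolds. Waves in hyperbolic space are also used in the recent preprint \cite{BR}, to bound Bochner--Riesz means from below. We know of no earlier characterization on a compact manifold of negative curvature.

We do not enlarge the range \eqref{range}. We also do not decide whether the condition in Theorem \ref{main}(b) is necessary in variable negative curvature.

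\subsection{Summary of Proof}
After the preliminaries of Section \ref{prelim}, there are three main steps.
\begin{itemize}
\item[(A)] In Section \ref{density} we run the density decomposition of \cite{HNS}, brought to this setting in \cite{De}, on time intervals far from the origin. Orthogonality depends only on differences of times, so the elapsed time enters only through $W$. Frequencies are then combined by a sharp function argument in the manner of \cite{Se,LS}.
\item[(B)] In Section \ref{spreadsec} we prove Proposition \ref{spread}.
\item[(C)] In Section \ref{hyp} we prove Theorem \ref{main}(b). The main point is that the geodesics joining two random points contribute to a kernel almost as if they were four-wise independent. The norm $H_p$ thus has the shape of Rosenthal's inequality \cite{Ro}. A related independence for generic Lagrangian states appears in \cite{IR}.
\end{itemize}
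Theorem \ref{jacobi} is proved in the appendix.

\section{Preliminary Setup}\label{prelim}

Fix $\tilde\beta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/8,8]$, and let $Q_R=\tilde\beta(P/R)$. For $R\ge1$ the kernels of $Q_R$ and $R^{-1}\nabla Q_R$ are $O(R^d\jb{R\,d(x,y)}^{-N})$, and the same holds for any such cutoff; see \cite[Chapter 4]{So}. In particular these cutoffs are uniformly bounded on every Lebesgue space, and by interpolation $\sum_{j\ge0}\|Q_{2^j}f\|_q^q\lesssim\|f\|_q^q$.

For $m$ supported in $[1/2,2]$, one has $C_p(m)\lesssim\Mp(m)$. This follows from the theorems of Mitjagin \cite{Mi} and Kim \cite{Ki1}, which need no hypothesis on the spectrum; see the proof of \cite[Lemma 8]{De}. Hence for every $m$,
\begin{equation}\label{lower}
C_p(m_s)\lesssim\Mp(m_s)\lesssim\Mp(m).
\end{equation}

Define
\[ T_R[g]=\int g(t)\,e^{itP/R}\beta^2(P/R)\,dt. \]
If $m$ is supported in $[1/2,2]$ and $C_p(m)<\infty$, then $m(P/R)=T_R[\wh m]$. Moreover $\|\wh m\|_1+\|\wh m\|_\infty\lesssim C_p(m)$, because $\alpha q>1$ and $\wh m=\wh m*\wh\beta$.

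For $R\ge1$, let $M_R$ be $M$ with distances multiplied by $R$ and measure multiplied by $R^d$. This does not change $L^p\to L^p$ norms. Put $u(t)=U_R(t/R)$ and $v(t)=\beta(P/R)u(t)$. We use the following short time estimate \cite[Proposition 12]{De}, which requires only the curvature of the cospheres. There is $\varepsilon>0$ such that on $M_R$,
\begin{equation}\label{kernel}
|u(t)(x,y)|\lesssim_N\jb t^{-\frac{d-1}2}\sum\nolimits_\pm\jb{|t|-d_\pm(x,y)}^{-N}\qquad(|t|\le2\varepsilon R).
\end{equation}
The same holds with powers of $\beta$ in place of $\beta$. Here $d_\pm$ are the forward and backward distances of the Finsler metric dual to the principal symbol. For these $t$, the shell $\{||t|-d_\pm|\le s\}$ has measure $O(s(|t|+s)^{d-1})$ in either variable.

Until the end of Section \ref{density} we assume
\begin{equation}\label{hypW}
W(T)\lesssim T^\kappa e^{bT},\qquad \kappa,b\ge0,\qquad(d-\kappa)\sigma>1/2.
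\end{equation}
This forces $\kappa<d-1$. Let $V(t)=\jb t^{d-1}$ for $|t|\le\varepsilon R$, and $V(t)=R^{d-1}\jb{t/R}^\kappa e^{b|t|/R}$ otherwise. If $f$ is supported in a ball of $M_R$ of radius $r$, where $1\le r\lesssim\jb t$, then
\begin{equation}\label{L1}
\|u(t)f\|_1\lesssim(rV(t))^{1/2}\|f\|_2.
\end{equation}
For $|t|>\varepsilon R$ this is \eqref{Wdef}, rescaled. Otherwise apply Cauchy--Schwarz on the two shells of thickness $Cr$ about the center of the ball. By \eqref{kernel}, their complement contributes $O(\jb t^{(d-1)/2}r^{-N}\|f\|_1)$.

\section{Analysis of Long Times via Density Methods}\label{density}

\subsection{Estimates at a Single Frequency}

\begin{prop}\label{spacetime}
Let $I$ be either $[-\varepsilon R,\varepsilon R]$, or an interval of length $\varepsilon R$ disjoint from it. Then
\[
\Big\|\int_Iv(t)F_t\,dt\Big\|_p\lesssim\Big(\int_IV(t)^{\sigma p}\|F_t\|_p^p\,dt\Big)^{1/p}.
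\]
\end{prop}

\begin{proof}
For $z=(x,t)\in M_R\times I$, put $S_z=v(t)\delta_x$. In the first case, split $I$ into blocks $I_k=\{2^k\le\jb t<2^{k+1}\}$ and put $\ell_k=2^k$. In the second case, use a single block with $\ell_k=R$. On each block $V$ is comparable to a constant $V_k$.

Partition $M_R\times I$ into cells of unit size. The integral is an average of sums with one term from each cell, the coefficient having modulus $\|F\|_{L^1(\mathrm{cell})}$. By H\"older's inequality on the cells, and Marcinkiewicz interpolation within \eqref{range}, it suffices to prove
\begin{equation}\label{restricted}
\Big\|\sum_kV_k^{1/2}\sum_{z\in E_k}c_zS_z\Big\|_p\lesssim\mu^{1/p},\qquad\mu=\sum_kV_k\#E_k.
\end{equation}
Here $|c_z|\le1$, and $E_k\subset M_R\times I_k$ has at most one point in each cell.

For dyadic $A\ge1$, let $E_k(A)$ consist of the $z\in E_k$ with
\[ A\le\sup\nolimits_{1\le r\le\ell_k}r^{-1}\#(E_k\cap B(z,r))<2A. \]
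Let $G_k=V_k^{1/2}\sum_{E_k(A)}c_zS_z$. We claim that for $E\subset E_k(A)$,
\begin{equation}\label{gram}
\Big\|\sum\nolimits_Ec_zS_z\Big\|_2^2\lesssim A^{2/(d-1)}\#E.
\end{equation}
By the group law, $|\langle S_z,S_{z'}\rangle|$ obeys \eqref{kernel} at time $t-t'$. By Schur's test, the Gram matrix of the points in a unit time interval has norm $O(1)$. For a time interval of length $L=A^{2/(d-1)}$, the norm is therefore $O(L)$. Cut the time axis into such intervals. The part of the Gram matrix coming from non-adjacent intervals has row sums
\[ \lesssim1+\sum\nolimits_{L\lesssim2^j\lesssim\ell_k}A2^j2^{-j(d-1)/2}\lesssim AL^{-(d-3)/2}=L. \]
This proves \eqref{gram}.

Now let $z\in E_k$ and $k'\le k-3$. The shells of radius $|t|$ and thickness $2^{k'+j}$ about $x$ are covered by $O(2^{jd}V_k/V_{k'})$ balls of radius $2^{k'}$. Above each ball lie $O(A2^{k'})$ points of $E_{k'}(A)$. So \eqref{kernel} gives
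\[ |\langle G_k,G_{k'}\rangle|\lesssim A2^{-k'(d-3)/2}\,V_k\#E_k. \]
Sum this over the $k'$ with $2^{k'(d-3)/2}\ge A$. Treat the other $O(\log2A)$ indices by Cauchy--Schwarz. With \eqref{gram}, this yields
\begin{equation}\label{L2sum}
\Big\|\sum G_k\Big\|_2\lesssim(\log2A)^{1/2}A^{1/(d-1)}\mu^{1/2}.
\end{equation}

By Vitali's lemma, $E_k(A)$ is covered by balls with centers $(x_i,t_i)\in E_k$ and radii $5r_i$, where $1\le r_i\le\ell_k$ and $\sum r_i\lesssim\#E_k/A$. Assign each point to one ball, and suppose the $i$th ball receives $n_i\ge1$ points. The corresponding sum of the $c_zS_z$ is $u(t_i)g$, where $g=\sum c_zu(t-t_i)\delta_x$. The proof of \eqref{gram} applies to $g$. By \eqref{kernel}, the $L^2$ norms of $g$ on the unit cells outside $B(x_i,Cr_i)$ have sum $O(1)$. Hence \eqref{L1} gives $\|u(t_i)g\|_1\lesssim(V_kr_in_i)^{1/2}A^{1/(d-1)}$. By Cauchy--Schwarz in $i$,
\[ \Big\|\sum G_k\Big\|_1\lesssim A^{1/(d-1)-1/2}\mu. \]
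Together with \eqref{L2sum}, this gives $\|\sum G_k\|_p\lesssim(\log2A)^{1/2}A^{1/(d-1)-\sigma}\mu^{1/p}$. Summing over $A$ proves \eqref{restricted}.
\end{proof}

\subsection{Combining Frequencies}
Put $w_R(t)=\jb t^{d-1}e^{b|t|/R}$, so that $V\lesssim w_R$.

\begin{prop}\label{glue}
For $R\ge1$ we have $\|T_R[g]\|_{p\to p}\lesssim\|w_R^\sigma g\|_p$. More generally, for finite sums,
\[ \Big\|\sum\nolimits_{j\ge0}T_{2^j}[g_j]\Big\|_{p\to p}\lesssim\sup\nolimits_j\|w_{2^j}^\sigma g_j\|_p. \]
\end{prop}

\begin{proof}
Apply Proposition \ref{spacetime} with $F_t=g(t)f$ on consecutive intervals. On the $n$th interval from the origin, $V\lesssim\jb n^{\kappa-d+1}w_R$. The first claim follows by H\"older's inequality, since \eqref{hypW} says exactly that $(d-1-\kappa)\sigma q>1$.

The adjoint of $T_R[g]$ is $T_R[\overline{g(-\cdot)}]$, so we may work on $L^q$. Let $\mathcal A_\rho F(x)$ be the mean of $|F|$ over $B(x,\rho)\subset M$. We claim that for some $c>0$ and all $l\ge0$,
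\begin{equation}\label{gain}
\|\mathcal A_{2^l/R}\,T_R[g1_{|t|>\varepsilon2^l}]f\|_q\lesssim2^{-cl}\|w_R^\sigma g\|_p\|f\|_q.
\end{equation}
For $(p,q)=(1,\infty)$, this holds with $c=(d-1)/2$ by the dual of \eqref{L1}. For an exponent slightly larger than $p$, it holds with $c=0$ by the first claim. Note that $\|w_R^\sigma g\|_p=\|w_R^{-1/2}g\|_{L^p(w_Rdt)}$. So \eqref{gain} follows by linearizing $\mathcal A_\rho$ and using bilinear Riesz--Thorin interpolation.

Normalize the supremum to be $1$, so that $\|g_j\|_1\lesssim1$. Let $F=\sum T_{2^j}[g_j]f$ and $f_j=Q_{2^j}f$. The spectral theorem gives $\|F\|_2\lesssim\|f\|_2$. By the Fefferman--Stein inequality, it remains to bound $\sup_{n\ge0}\inf_{a\in\mathbb C}\mathcal A_{2^{-n}}(F-a)$ in $L^q$. Let $\mathbf M$ be the Hardy--Littlewood maximal operator. For given $n$, split $F$ into three parts.

The terms $j\le n$ have oscillation $\lesssim\sum_{j\le n}2^{j-n}\mathbf M(T_{2^j}[g_j]f_j)$, by the gradient bound for $Q_{2^j}$. Dominating a supremum in $j$ by an $\ell^q$ sum, we see that they contribute $O((\sum\|f_j\|_q^q)^{1/q})$.

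The operator $\sum_{j>n}T_{2^j}[g_j1_{|t|\le\varepsilon2^{j-n}}]$ is bounded on $L^2$. By \eqref{kernel}, its kernel is $O(2^{nd}(2^nd(x,y))^{-N})$ when $d(x,y)\ge C2^{-n}$. So it contributes $O(\mathbf M(|f|^2)^{1/2})$, which is acceptable because $q>2$.

The remaining part contributes at most
\[ \sum\nolimits_{l\ge1}\sup\nolimits_j\mathcal A_{2^{l-j}}T_{2^j}[g_j1_{|t|>\varepsilon2^l}]f_j. \]
By \eqref{gain}, this has $L^q$ norm $\lesssim\sum_l2^{-cl}(\sum_j\|f_j\|_q^q)^{1/q}\lesssim\|f\|_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The lower bound is \eqref{lower}. By dilation invariance, it suffices to bound $m(P)$, acting on finite sums of eigenfunctions. It equals $\sum_{j\ge0}T_{2^j}[\wh{m_{2^j}}]$, plus an operator involving a fixed finite set of eigenfunctions. The latter has norm $\lesssim\sup|m|\lesssim\sup_sC_p(m_s)$. Now apply Proposition \ref{glue} with $b=0$.
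\end{proof}

\section{Spreading Estimates For the Half-Wave Equation}\label{spreadsec}

We prove Proposition \ref{spread}. We may assume $\rho\le1$. By Cauchy--Schwarz, \eqref{Wdef} holds with $O(A)$ in place of $W(T)$ if for each ball $B$ of radius $\rho$ there is a set $B^*$ with
\begin{equation}\label{exc}
|B^*|\lesssim A\rho,\qquad\sup_{y\in B}\int_{M\setminus B^*}|U_R(t)(x,y)|\,dx\lesssim(A\rho^{1-d})^{1/2}.
\end{equation}
For $t$ in a fixed bounded interval, the exceptional set of Seeger, Sogge and Stein \cite{SSS} has measure $O(\rho)$. Their kernel estimates bound the integral by $O_N(R^{(d-1)/2}(R\rho)^{-N})$. Thus $W(T)$ is always finite.

\subsection{Periodic Flows}
If $\Pi$ is a period, then $U=e^{i\Pi P}$ is a unitary pseudodifferential operator of order zero \cite{DG}. For smooth $\phi$, the commutator $[\phi,U]$ has order $-1$, so $\|[\phi,U]Q_R\|_{2\to2}\lesssim1/R$. Since $U$ commutes with $Q_R$, for $n\ge0$ the operator
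\[ [\phi,U^nQ_R]=U^n[\phi,Q_R]+\sum\nolimits_{i=0}^{n-1}U^i[\phi,U]Q_RU^{n-1-i} \]
has norm $O(\jb n/R)$ on $L^2$. The same holds for $n<0$.

Let $f$ be supported in $B(x_0,\rho)$, let $t=n\Pi+s$ with $|s|\le\Pi$, and put $g=U^nQ_Rf$. Taking for $\phi$ the coordinates of an embedding of $M$ gives $\|d(\cdot,x_0)g\|_2\lesssim\jb n\rho\|f\|_2$. Split $g$ into its part on $B(x_0,\jb n\rho)$ and its parts on the surrounding dyadic annuli. Since $W(\Pi+1)<\infty$,
\[ \|U_R(t)f\|_1=\|U_R(s)g\|_1\lesssim\sum\nolimits_{j\ge0}(2^j\jb n\rho)^{1/2}2^{-j}\|f\|_2. \]
This proves (i).

\subsection{Symmetric Spaces}
Write $M=G/K$, with $G$ compact and base point $o$. The metric comes from an invariant inner product on $\mathfrak g=\mathfrak k\oplus\mathfrak p$. We may assume $t\ge1$. For a unit vector $X\in\mathfrak p$ and small $s$, define the plate
\[ \Pi_X(s)=\{\exp(Z)o:Z\in\mathfrak p,\ |Z|\le s,\ |\langle Z,X\rangle|\le s^2\}. \]
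For larger $s$, let $\Pi_X(s)=M$. Put $\Omega(s)=\bigcup_X\exp(tX)\Pi_X(s)$. We claim that
\begin{equation}\label{Omega}
|\Omega(s)|\lesssim t^{r-1}s^2.
\end{equation}
Write $X=\mathrm{Ad}(k)H$, where $H$ is a unit vector in a maximal abelian subspace $\mathfrak a\subset\mathfrak p$, and $k\in K/Z_K(\mathfrak a)$, a manifold of dimension $d-r$. Divide the parameters into $O(t^{r-1}s^{1-d})$ cells of size $s$ in $k$ and $s/t$ in $H$. Within a cell, the endpoint $k\exp(tH)o$ of the geodesic and its tangent vector move by $O(s)$. By the Gauss lemma the endpoint moves orthogonally to the tangent, and hence by $O(s^2)$ in any one of these tangent directions. So the plates from a cell lie in a set of measure $O(s^{d+1})$. This proves \eqref{Omega}.

Take a smooth partition of unity $\{\chi_X\}$ into $O(R^{(d-1)/2})$ cones of aperture $R^{-1/2}$, and a cutoff $\zeta$ to a small neighborhood of $o$. In exponential coordinates, put $f_X=\zeta\,\mathcal F^{-1}[\chi_X\tilde\beta(|\cdot|/R)]$. By the pseudodifferential calculus, $U_R(t)\delta_o=\sum_XU_R(t)f_X+O_{L^2}(R^{-N})$. Each $f_X$ is $R^{(d+1)/2}$ times a Schwartz bump adapted to $\Pi_X(R^{-1/2})$.

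For $Y\in\mathfrak g$, let $D_Y$ be $-i$ times the corresponding Killing field. Complete $X$ to an orthonormal basis $X,Y_1,Y_2,\dots$ of $\mathfrak g$. Then
\[ L=P^2-D_X^2=\sum D_{Y_i}^2 \]
commutes with $P$ and $D_X$. At $o$, the fields $Y_i$ have no component along $X$. So $R^{-1/2}D_{Y_i}$ preserves the class of bumps above, and $\|L^Nf_X\|_2\lesssim R^NR^{(d+1)/4}$.

For the same reason, the derivatives of $(|Z|^4+\langle Z,X\rangle^2)^{1/4}$ along the $Y_i$ are bounded near $o$. Finite propagation speed for sums of squares (the usual energy estimate; cf.\ \cite{Me}) now shows that $\cos(s_1\sqrt L)$ maps functions supported in $\Pi_X(s)$ to functions supported in $\Pi_X(C(s+|s_1|))$.

We claim that for $\lambda\ge1$, outside $\bigcup_\pm\exp(\pm tX)\Pi_X(Ct\lambda R^{-1/2})$,
\begin{equation}\label{packet}
U_R(t)f_X\ \text{ has $L^2$ norm }\ O_N(\lambda^{-N}R^{(d+1)/4}).
\end{equation}
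We may assume that $t\lambda R^{-1/2}$ is small. With acceptable errors, we may insert the factor $\chi_0(\sqrt L/\lambda R^{1/2})$, where $\chi_0$ is an even bump equal to $1$ near $0$, and then restrict $f_X$ to $\Pi_X(\lambda R^{-1/2})$. The operator becomes $\sum_\pm e^{\pm itD_X}F_\pm(\sqrt L,D_X)$, where
\[ F_\pm(a,\xi)=e^{it(\sqrt{a^2+\xi^2}-|\xi|)}\beta\big(\sqrt{a^2+\xi^2}/R\big)\chi_0(a/\lambda R^{1/2})1_{\pm\xi>0}. \]
In the variables $(a/\lambda R^{1/2},\xi/R)$, this function has bounded support, and each derivative costs $O(t\lambda^2)$. Up to an error of norm $O(\lambda^{-N})$, Fourier inversion therefore writes $F_\pm(\sqrt L,D_X)$ as a superposition of operators $\cos(s_1\sqrt L)e^{is_2D_X}$, with $|s_1|\lesssim t\lambda R^{-1/2}$ and $|s_2|\lesssim t\lambda^2/R$. This proves \eqref{packet}.

Use Cauchy--Schwarz, and sum \eqref{packet} over the dyadic multiples of $\lambda$ and over $X$. The $L^1$ norm of $U_R(t)\delta_o$ outside $\Omega(Ct\lambda R^{-1/2})$ is then $\lesssim1+t^{(d+1)/2}\lambda^{-N}R^{(d-1)/2}$. For $\lambda=(t^\epsilon R\rho)^{1/2}$ and large $N$, this is $O(\rho^{(1-d)/2})$. Moving the source within $B(o,\rho)$ translates the picture by $O(\rho)$, which only changes $C$. By \eqref{Omega}, we obtain \eqref{exc} with $A=t^{r+1+\epsilon}$. This proves (ii).

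\subsection{Nonpositive Curvature}
Let $|t|\ge1$. We have $U_R(t)=2\int R\wh\beta(R(s-t))\cos(sP)\,ds$. Smoothly restricting to $|s-t|\le1/2$ changes the kernel by $O(R^{-N})$. On the universal cover, the kernel of $\cos(sP)$ is supported at distances $r\le|s|$. By B\'erard \cite{Be}, it is a finite sum of the Hadamard distributions $|s|\chi_+^{j-(d+1)/2}(s^2-r^2)$, plus a remainder of any prescribed finite smoothness; the coefficients and the remainder are $O(e^{C|s|})$. Integrating in $s$ and summing over deck transformations $\gamma$ gives
\[ |U_R(t)(x,y)|\lesssim_NR^{-N}+e^{C_N|t|}R^{\frac{d+1}2}\sum_{d(x,\gamma y)\le|t|+1}\jb{R(|t|-d(x,\gamma y))}^{-N}. \]
Let $B^*$ be the projection to $M$ of the $3\rho$-neighborhood of the sphere of radius $|t|$ about the center of $B$. With $N=d+1$, we get \eqref{exc} for $A=e^{b|t|}$. This proves (iii).

\section{Analysis of Hyperbolic Manifolds via Fourth Moments}\label{hyp}

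\subsection{The Upper Bound}
Assume that the curvature is nonpositive, so \eqref{hypW} holds with $\kappa=0$. Hassell and Tacy \cite[\S\S2--3]{HT} proved that for $1\le p<2(d+1)/(d+3)$ and $\lambda\ge2$,
\begin{equation}\label{HT}
\|1_{[\lambda,\lambda+1/\log\lambda]}(P)\|_{p\to2}\lesssim\lambda^{d\sigma-1/2}(\log\lambda)^{-1/2}.
\end{equation}
We use this as unit spectral clusters are used in \cite{Ki2}.

\begin{lemma}\label{split}
Let $m$ be supported in $[1/2,2]$, with $H_p(m)\le1$. For $R\ge1$ and $\Lambda\ge2(b+d)$, we can write $\wh m=g_0+g_1$ so that, for all $R'\in[R,2R]$,
\begin{align*}
\|\jb t^\alpha e^{(b+d)|t|/R}g_0\|_p&\lesssim C_p(m)+e^{-\Lambda/2},\\
R^{d\sigma}\|g_1\|_2+\|T_{R'}[g_1]\|_{p\to2}&\lesssim\Lambda^{d\sigma}.
\end{align*}
\end{lemma}

\begin{proof}
The infimum defining $H_p$ is also $O(1)$ at scales below $1$. At the cost of a factor $2$, we may take $g_0$ and $g_1$ to be restrictions of $\wh m$ to complementary sets. At the scale $S/(d\log S)$ we have $\|g_0\|_{L^p(|t|>S)}\lesssim S^{-d}$ and $\|g_0\|_\infty\lesssim1$. Hence
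\begin{equation}\label{tail}
\|\wh m\|_{L^2(|t|>S)}\lesssim(S/\log S)^{-d\sigma}H_p(m)\qquad(S\ge2).
\end{equation}
Now take the decomposition at the scale $R/\Lambda$, and move the interval $[-R,R]$ into $g_0$. Only the operator bound remains to be proved.

Let $L=R\log(8R)$ and $\mu(\lambda)=\int g_1(t)e^{it\lambda}dt$. For a partition into intervals $I$ of length $1/L$, Sobolev's inequality gives $\sum_I\sup_I|\mu|^2\lesssim L\|\jb{t/L}g_1\|_2^2$. By orthogonality and \eqref{HT},
\[ \|T_{R'}[g_1]\|_{p\to2}\lesssim R^{d\sigma}\|\jb{t/L}g_1\|_2\lesssim\Lambda^{d\sigma}+\sum\nolimits_{j\ge1}2^j(j2^{-j})^{d\sigma}. \]
The last step uses \eqref{tail}, and the series converges because $d\sigma>1$.
\end{proof}

To prove the upper bound in Theorem \ref{main}(b), decompose $m(P)$ as in the proof of Theorem \ref{general}. Apply the lemma to $m_{2^j}$, with $R=2^j$ and fixed $\Lambda$. Proposition \ref{glue} handles the terms $g_{0,j}$. For the others, the Littlewood--Paley inequality gives
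\[ \Big\|\sum T_{2^j}[g_{1,j}]^*f\Big\|_q^2\lesssim\sum\|T_{2^j}[g_{1,j}]^*Q_{2^j}f\|_q^2\lesssim\sum\|Q_{2^j}f\|_2^2\lesssim\|f\|_q^2. \]

\subsection{Geodesics in General Position}
From now on $M=\Gamma\backslash\HH^d$ and $\varrho=(d-1)/2$. Lifting $z=(x,y)\in M^2$ locally, put $d_\gamma(z)=d(x,\gamma y)$ and $\xi_\gamma=\nabla d_\gamma=(\theta_\gamma,\omega_\gamma)$. The components $\theta_\gamma$ and $\omega_\gamma$ are unit vectors. Where $d_\gamma\ge1$, all derivatives of $d_\gamma$ are uniformly bounded, and
\begin{equation}\label{hess}
\operatorname{Hess}d_\gamma(\dot x,\dot y)=|\dot x|^2+|\dot y|^2-(\theta_\gamma\cdot\dot x)^2-(\omega_\gamma\cdot\dot y)^2+O(e^{-d_\gamma})
\end{equation}
on unit vectors. For a function $k$ on $[1,\infty)$, write $k^\Gamma=\sum_\gamma k(d_\gamma)$, and let $\|k\|_{(s)}$ be its norm in $L^s(e^{2\varrho r}dr)$.

We need two elementary facts. First, for fixed $z$, any $\xi$, and $\epsilon\gtrsim e^{-l/2}$,
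\begin{equation}\label{count}
\#\{\gamma:|d_\gamma-l|\le1,\ |\xi_\gamma-\xi|\le\epsilon\}\lesssim\epsilon^{2d-2}e^{2\varrho l}.
\end{equation}
By covering, we may take $\epsilon=e^{-l/2}$. The midpoints of the segments $[x,\gamma y]$ then lie within $O(1)$ of one point $o_1$. Their images under $\gamma^{-1}$ lie within $O(1)$ of one point $o_2$. So $d(o_1,\gamma o_2)\lesssim1$, which leaves $O(1)$ elements.

Second, for $F\ge0$ and $0<\eta\le1$,
\begin{equation}\label{pair}
\int_{M^2}\sum_{\gamma_1\ne\gamma_2}F(d_{\gamma_1})F(d_{\gamma_2})1_{|\omega_{\gamma_1}\wedge\omega_{\gamma_2}|\le\eta}\lesssim\eta\|F\|_{(1)}^2,
\end{equation}
and likewise for $\theta$. To see this, unfold the $y$ integral to $\HH^d$, leaving a sum over $\gamma\ne e$. Let $r_1,r_2$ be the distances from $y$ to $x,\gamma x$, let $\varphi$ be the angle at $y$, and let $s=d(x,\gamma x)\gtrsim1$. By the laws of cosines and sines, $dy$ pushes forward to
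\[ c\,(\sin\varphi)^{d-3}(\sinh r_1\sinh r_2/\sinh s)^{d-2}\,dr_1dr_2. \]
Now use $d\ge4$ and $\sum_{\gamma\ne e,\ s\le r_1+r_2}(\sinh s)^{2-d}\lesssim e^{r_1+r_2}$.

Given a set $E\subset\RR$, call a tuple of distinct elements $\gamma_1,\dots,\gamma_n$ \emph{active} at $z$ if every $d_{\gamma_i}(z)$ lies in $E$. We abbreviate the subscript $\gamma_i$ to $i$. Let $h$ be the least singular value of $(\xi_1,\dots,\xi_n)$.

\begin{lemma}\label{GP}
There is $c_0>0$ with the following property. Let $T$ be large, $E\subset[T-1,6T]$, and $\mathfrak n\ge\max(1,\|1_E\|_{(1)})$.
\begin{enumerate}
\item[(a)] For $n\le4$ and $e^{-T/3}\lesssim\eta\lesssim1$, the number of active $n$-tuples with $h\sim\eta$ has integral $O(\eta^2\mathfrak n^n)$ over $M^2$.
\item[(b)] The set of $z$ at which some active quadruple has $h\le2e^{-T/3}$ has measure $O(e^{-c_0T}\mathfrak n^4)$.
\end{enumerate}
\end{lemma}

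\begin{proof}
For integers $l$, put $E_l=E\cap[l-2,l+2]$, so that $\sum e^{2\varrho l}|E_l|\lesssim\mathfrak n$.

(a) The case $n=1$ is unfolding, and we proceed by induction. After a permutation, $\xi_n$ is at distance $\sim\eta$ from the span of the other gradients. Fix a ball $B$ of radius $c\eta$, and fix $\gamma_1,\dots,\gamma_{n-1}$. The span has dimension at most three, so at the center of $B$ the vector $\xi_n$ lies in one of $O(\eta^{-2})$ balls of radius $\eta$. By \eqref{count}, there are $O(\eta^{2d-4}e^{2\varrho l})$ choices of $\gamma_n$ with $|d_n-l|\le1$ there.

For each choice, let $Y$ be a unit field on $2B$ in the span of $\xi_1,\dots,\xi_n$, orthogonal to $\xi_1,\dots,\xi_{n-1}$. It has Lipschitz constant $O(1/\eta)$, and $|Yd_n|\sim\eta$. For times up to $c\eta$, its flow has Jacobian $\sim1$ and preserves $d_1,\dots,d_{n-1}$. Averaging along this flow gives
\[ |\{z\in B:d_1,\dots,d_n\in E\}|\lesssim\eta^{-2}|E_l|\,|\{z\in2B:d_1,\dots,d_{n-1}\in E\}|. \]
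Summing over $\gamma_n$ and $l$ produces the factor $\eta^{2d-6}\mathfrak n\lesssim\eta^2\mathfrak n$. The shorter tuple has $h\gtrsim\eta$. By induction, the sum over these tuples and over a boundedly overlapping cover by balls is $O(\mathfrak n^{n-1})$.

(b) Put $\eta_4=e^{-T/3}$, $\eta_3=\eta_4^{1/K}$ and $\eta_2=\eta_3^{1/K}$, with $K$ large. The exponents $C$ below do not depend on $K$. We call
\begin{itemize}
\item a pair degenerate if $\min(|\theta_1\wedge\theta_2|,|\omega_1\wedge\omega_2|)<\eta_2$;
\item a triple degenerate if $\max(|\theta_1\wedge\theta_2\wedge\theta_3|,|\omega_1\wedge\omega_2\wedge\omega_3|)<\eta_3$;
\item a quadruple degenerate if $h\le2\eta_4$.
\end{itemize}
By \eqref{pair}, degenerate active pairs occur on a set of measure $O(\eta_2\mathfrak n^2)$. It remains to treat degenerate active $n$-tuples, for $n=3,4$, which have no degenerate proper subtuple. Put $\epsilon=\eta_n$ and $\eta=\eta_{n-1}$.

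Let $\mathcal T=\{\xi_1,\dots,\xi_{n-1}\}^\perp$. Choose $c_i$, with $c_n=1$, so that $\sum c_i\xi_i\in\mathcal T$. Let $Q$ be the restriction to $\mathcal T$ of
\[ \sum\nolimits_ic_i\big(|\dot x|^2+|\dot y|^2-(\theta_i\cdot\dot x)^2-(\omega_i\cdot\dot y)^2\big), \]
and let $s_2(Q)$ be its second largest singular value. We claim that
\begin{equation}\label{rank}
\Big|\sum c_i\xi_i\Big|+s_2(Q)\gtrsim\eta^C.
\end{equation}
Consider all configurations of unit vectors whose proper subtuples are nondegenerate with threshold $\eta$. They form a compact set, and the minimum of the left side over this set is a semialgebraic function of $\eta$. A positive semialgebraic function is bounded below by a power near $0$ \cite[\S2.6]{BCR}. So we need only show that $\sum c_i\xi_i=0$ implies $\operatorname{rank}Q\ge2$.

If $\sum c_i\ne0$, then $Q$ is definite on the subspace where $\dot x\perp\theta_i$ and $\dot y\perp\omega_i$ for all $i$. This subspace has dimension at least $2(d-3)\ge2$.

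If $\sum c_i=0$, then $\sum c_i(1,\theta_i)=0$. No three points of a sphere are collinear, so $n=4$ and every $c_i\ne0$. By symmetry, assume that $\omega_1,\omega_2,\omega_3$ are independent. Then $(\omega_i\cdot\dot y)_i$ takes every value in $c^\perp\subset\RR^4$, so each $\dot x$ extends to a vector of $\mathcal T$. On that vector $Q=-2\sum c_is_i^2$, where $s_i=\theta_i\cdot\dot x$. These vectors $s$, together with $\mathbf 1=(1,1,1,1)$, span $c^\perp$. For the nondegenerate form $\sum c_is_i^2$ on $\RR^4$, the vector $\mathbf 1$ is null and has orthogonal complement $c^\perp$. So the form has rank two on $c^\perp/\RR\mathbf 1$. This proves \eqref{rank}.

Fix a ball $B$ of radius $\epsilon$ and a tuple of the kind above at some $z_0\in B$. Use as coordinates $d_1,\dots,d_{n-1}$ and the projection $w$ to $\mathcal T$ of normal coordinates at $z_0$. On a ball of radius $\eta^C$, this change of variables and its inverse have three derivatives bounded by $\eta^{-C}$. At $z_0$, by \eqref{hess},
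\[ \partial_wd_n=\sum c_i\xi_i,\qquad\partial_w^2d_n=\sum c_i\operatorname{Hess}d_i|_{\mathcal T}=Q+O(\eta^{-C}e^{-T}). \]
Take a coordinate cube of side $O(\epsilon)$ containing $B$. If $K$ is large, \eqref{rank} leaves two possibilities on the whole cube. Either a fixed $w$ derivative of $d_n$ has size at least $\eta^C$, or the gradient of $d_n$ in two fixed $w$ variables is bi-Lipschitz in those variables, with constants $\eta^{\pm C}$.

In the second case, consider a slice in these two variables. The part where the gradient has size $\sim s$ is covered by $\eta^{-C}$ discs of radius at most $s$, on each of which one directional derivative is $\sim s$. This part meets $\{d_n\in E_l\}$ in area $O(\eta^{-C}|E_l|)$. Sum over dyadic $s\ge e^{-5dT}$, and bound the rest of the slice by its area. In the first case, integrate in the one variable. Either way,
\begin{multline*}
|\{z\in B:d_1,\dots,d_n\in E\}|\\ \lesssim\eta^{-C}\epsilon^{-2}(T|E_l|+e^{-10dT})\,|\{z\in\eta^{-C}B:d_1,\dots,d_{n-1}\in E\}|.
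\end{multline*}

Given $B$ and $\gamma_1,\dots,\gamma_{n-1}$, degeneracy puts $\xi_n$ within $\eta^{-C}\epsilon$ of a product of two circles if $n=3$, and of a two-sphere if $n=4$. By \eqref{count}, there are $O(\eta^{-C}\epsilon^{2d-4}e^{2\varrho l})$ choices of $\gamma_n$ for each $l$. Sum as before, using (a) for the shorter tuple. The total measure is $O(\eta^{-C}\epsilon^2T\mathfrak n^n)$, which is $O(\epsilon\,\mathfrak n^4)$ for large $K$.
\end{proof}

\subsection{A Fourth Moment Estimate}

\begin{prop}\label{fourth}
The following holds for sufficiently small $\delta>0$ and large $T$. Let $E\subset[T,5T]$ be a nonempty union of intervals of length at least $1/R$, with $\|1_E\|_{(1)}\le e^{\delta T}$. Let $k,k^\flat$ be smooth functions supported in $E$ and bounded by $1$, with $|k-R^{-1}\partial_rk^\flat|\le1/R$. Then $k^\Gamma=\Psi'+\Psi''$, where
\[ \|\Psi'\|_{L^4(M^2)}\lesssim\|k\|_{(2)}+\|k\|_\infty+e^{-\delta T},\qquad\|\Psi''\|_{L^2(M^2)}\lesssim e^{-\delta T}. \]
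\end{prop}

\begin{proof}
We may assume that $k$ is real. The hypotheses force $R\ge e^T$. Put $\eta=e^{-16\delta T}$ and $\ell=\eta^{-2}/R$. Let $Z$ be the set where an active quadruple has $h\le e^{-T/3}$. Apply Lemma \ref{GP}(b) to the $C\ell$-neighborhood of $E$, with $\mathfrak n\sim\eta^{-2}e^{\delta T}$. For small $\delta$, it shows that the $3\ell$-neighborhood of $Z$ has measure $O(\eta^2)$. Choose a smooth $0\le\phi\le1$ which vanishes on $Z$, equals $1$ outside that neighborhood, and has $|\nabla\phi|\lesssim1/\ell$. Put $\Psi'=\phi k^\Gamma$ and $\Psi''=(1-\phi)k^\Gamma$.

Let $D=(k^2)^\Gamma$. By \eqref{pair}, $\|D\|_2^2\lesssim\|k\|_{(4)}^4+\|k\|_{(2)}^4\lesssim\|k\|_\infty^4+\|k\|_{(2)}^4$. By Newton's identities,
\[ (k^\Gamma)^2=D+\sum k(d_1)k(d_2),\qquad(k^\Gamma)^4\le CD^2+2\sum k(d_1)\cdots k(d_4), \]
with sums over tuples of distinct elements. Integrate these against $(1-\phi)^2$ and $\phi^4$ respectively. Note that $\int(1-\phi)^2D\lesssim\eta e^{\delta T}$. Split each term in the sums smoothly according to the size of $J=|\xi_1\wedge\dots\wedge\xi_n|$, which satisfies $h^4\lesssim J\lesssim h$.

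The pairs with $J\lesssim\eta$ contribute $O(\eta e^{2\delta T})$, by \eqref{pair}. On the support of $\phi$, the active quadruples with $J\lesssim\eta$ have $e^{-T/3}\le h\lesssim\eta^{1/4}$. By Lemma \ref{GP}(a), they contribute $O(\eta^{1/2}e^{4\delta T})$.

Where $J\gtrsim\eta$, there is a field $Y$ with $Yd_n=1$ and $Yd_i=0$ for $i<n$, such that $|Y|\lesssim\eta^{-1}$ and $|\nabla Y|\lesssim\eta^{-2}$. Replace $k(d_n)$ by $R^{-1}Y[k^\flat(d_n)]$ and integrate by parts. No derivative falls on the other factors $k(d_i)$. So we gain a factor $R^{-1}(\eta^{-1}\ell^{-1}+\eta^{-3})\lesssim\eta$. By Lemma \ref{GP}(a), these terms contribute $O(\eta e^{4\delta T})$.

All the errors are $O(e^{-4\delta T})$, which proves the proposition.
\end{proof}

\subsection{The Lower Bound}
By \eqref{lower}, it suffices to prove $H_p(m)\lesssim\Mp(m)$ for $m$ compactly supported in $(1/2,2)$. Averaging over dilations does not increase $\Mp$, and $H_p$ is lower semicontinuous under $L^2$ convergence. So we may assume that $m$ is smooth. Then $H_p(m)<\infty$, as one sees by taking $g_0=\wh m1_{[-R,R]}$. We normalize $H_p(m)=1$, and must show that $\Mp(m)\gtrsim1$.

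Fix $\delta<1/d$ as in Proposition \ref{fourth}, and put $\delta_1=\delta/20$. Two large constants $\Lambda$ and $T_0$ will be chosen at the end. Implicit constants do not depend on them.

\emph{Step 1: Choosing the frequency.} Let $a_n$ be the $L^2$ norm of $\wh m$ on $[n-\frac12,n+\frac12]$, and put $\Theta_n=\jb n^{d\sigma+1/2}a_n$. Since $\wh m=\wh m*\wh\beta$, we have $\sum\Theta_n^p/\jb n\lesssim C_p(m)^p$. Define
\[ \mathcal N(R)=\Big\{n:\ \log\Theta_n\ge T_0,\quad(\varrho-2\delta_1)\frac{|n|}R\le\log\Theta_n\le(\varrho-\delta_1)\frac{|n|}R\Big\}, \]
and $\mathcal G=\sup_{R>0}R^{d\sigma}\|a\|_{\ell^2(\mathcal N(R))}$. As $S$ runs through a fixed geometric progression, the sets $\mathcal N(S)$ cover all $n$ with $\log\Theta_n\ge T_0$.

Given $R\ge1$, assign the $n$th interval to $g_0$ if $|n|\le R$, or if $n\in\mathcal N(S)$ for some such $S\le\sigma R$. Assign the others to $g_1$. Then
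\[ R^{2d\sigma}\|g_1\|_2^2\lesssim\mathcal G^2+e^{T_0}C_p(m)^p. \]
If $n\in\mathcal N(S)$ and $S\le\sigma R$, then $\Theta_n\ge e^{|n|/S}$, so $\Theta_n^pe^{p|n|/R}\le\Theta_n^2e^{-p\sigma|n|/S}$. Hence the $n\in\mathcal N(S)$ with $|n|>R$ contribute $O(e^{-cR/S}\mathcal G^2)$ to $\|\jb t^\alpha e^{|t|/R}g_0\|_p^p$. Summing over $S$,
\[ 1=H_p(m)\lesssim C_p(m)+e^{T_0/2}C_p(m)^{p/2}+\mathcal G+\mathcal G^{2/p}. \]
If $C_p(m)$ exceeds a suitable constant depending on $T_0$, we are done by \eqref{lower}. Otherwise $\mathcal G\gtrsim1$. Replacing $m$ by $\overline m$ if necessary, we find $R$ and a set $\mathcal N\subset\mathcal N(R)$ of positive integers with
\[ A:=R^{d\sigma}\|a\|_{\ell^2(\mathcal N)}\gtrsim1. \]
Since $\Theta_n\lesssim\jb n^{(d+1)/2}$, for large $T_0$ every $n\in\mathcal N$ satisfies
\begin{equation}\label{times}
T_0/\varrho\le n/R\le d\log R.
\end{equation}

Let $\wh\nu$ be the restriction of $\wh m$ to the intervals indexed by $\mathcal N$. Then $|\wh{\beta^3\nu}(t)|\lesssim R^{-d\sigma-1/2}e^{\varrho|t|/R}$, and this function is $O(R^{-N})$ on $[-R,R]$. Now let $g_0,g_1$ be given by Lemma \ref{split}, and put $\epsilon=C_p(m)+e^{-\Lambda/2}$. Since $\beta^3m=m$, H\"older's inequality applied to $g_0$ gives
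\begin{equation}\label{pairing}
A^2=R^{2d\sigma}\int\wh m\,\overline{\wh{\beta^3\nu}}=R^{2d\sigma}\int g_1\,\overline{\wh{\beta^3\nu}}+O(\epsilon).
\end{equation}
Using this once with $\Lambda=2(b+d)$ gives $A^2\lesssim A+1$. Thus $A\sim1$.

\emph{Step 2: A test kernel.} Take a nonzero $0\le\phi\in C_c^\infty(0,\delta_1/4\varrho)$, and write $R'=e^\tau R$ for $\tau$ in its support. List the positive eigenvalues $\lambda_i$ of $P$ with multiplicity, and put
\[ w(\lambda)=R^{-d}\lambda^{-1}\sum\nolimits_i\phi\big(\log(\lambda_i/R\lambda)\big). \]
By \eqref{times}, $R$ is large. So by Weyl's law, $w\sim1$ on $[1/4,4]$, with uniformly bounded derivatives. Split $\nu=\sum\nu_T$ over dyadic $T\gtrsim T_0$, according to the condition $2T\le n/R<4T$. Put $A_T=R^{d\sigma}\|\wh\nu_T\|_2$, so that $\sum A_T^2=A^2$. Let $\Psi_T(\tau)$ be the kernel of $R^{-d/q}(\beta\nu_T/w)(P/R')$. We claim that
\begin{equation}\label{block}
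\Psi_T(\tau)=\Psi_T'+\Psi_T'',\qquad\|\Psi_T'\|_4\lesssim A_T+e^{-cT},\quad\|\Psi_T''\|_2\lesssim e^{-cT}.
\end{equation}

Let $\mathfrak b=\lambda^{\varrho-1}\beta/w$. Obtain $\mathfrak b_T$ by smoothly truncating $\wh{\mathfrak b}$ to $|t|\le e^{\delta_1T}$. Each Schwartz seminorm of $\mathfrak b-\mathfrak b_T$ is then $O_N(e^{-NT})$. With a constant $c_d\ne0$ to be fixed, define
\[ \psi^\flat(r)=c_dR^{-d/q}R'^{\varrho+1}\,\wh{\mathfrak b_T\nu_T}(R'r),\qquad\psi=R'^{-1}\partial_r\psi^\flat, \]
and put $k=\psi/\sinh^\varrho r$ and $k^\flat=\psi^\flat/\sinh^\varrho r$. Note that $\varrho+1-d/q=d\sigma+1/2$.

These functions are supported in the set $E\subset[T,5T]$ of $r$ with $|R'r-n|\le2e^{\delta_1T}$ for some $n$ in the block. The upper bound for $\Theta_n$ and the smallness of $\tau$ give $|k|+|k^\flat|\lesssim e^{-\delta_1r/2}$. The lower bound for $\Theta_n$ gives
\[ \|1_E\|_{(1)}\lesssim e^{17\delta_1T}R^{-1}\sum\Theta_n^2\lesssim e^{17\delta_1T}T^{d+1}A_T^2. \]
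Also $\|k\|_{(2)}\lesssim A_T$. For large $T_0$, Proposition \ref{fourth} applies at frequency $R'$, and gives \eqref{block} for $k^\Gamma$.

It remains to compare $k^\Gamma$ with $\Psi_T(\tau)$. The former is the kernel of $F(P)$, where
\[ F(\lambda)=|S^{d-1}|\int k(r)\varphi_\lambda(r)\sinh^{2\varrho}r\,dr, \]
and $\varphi_\lambda$ is the spherical function with eigenvalue $\lambda^2$. For the finitely many eigenvalues $\lambda\le\varrho+1$, integration by parts gives $|F(\lambda)|\lesssim e^{\delta T}/R\lesssim e^{-cT}$. For larger $\lambda$ and $r\ge1$, we use the classical asymptotic formula (see \cite{ST})
\[ \varphi_\lambda(r)\sinh^\varrho r=c\lambda^{-\varrho}\big(\cos(\lambda r-\pi\varrho/2)+O(r/\lambda)\big). \]
The $L^2(M^2)$ norm of a kernel is the $\ell^2$ norm of its multiplier over the spectrum. Since $\sum\lambda_i^{-d-1}<\infty$, the remainder contributes $O(T\|\psi\|_{L^1})=O(e^{-cT})$.

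If $\mathfrak b_T$ is replaced by $\mathfrak b$, the main term is exactly $R^{-d/q}(\beta\nu_T/w)(\lambda/R')$, for the right $c_d$. To estimate the cost of this replacement, recall that $[l,l+1]$ contains $O(l^{d-1})$ eigenvalues. Sobolev's inequality on these intervals bounds the cost by $O(e^{-NT}TA_T)$. This proves \eqref{block}.

\emph{Step 3: Summing the blocks.} Norms are now taken over $\RR\times M^2$. The function $\phi(\tau)\Psi_T(\tau)$ is a superposition of terms with phase $te^{-\tau}\lambda_i/R$, where $t\sim RT$ and $\lambda_i\sim R$. Let $\Delta_T$ be a sufficiently wide smooth cutoff to frequencies of size $\sim RT$ in the variable $\tau$. Non-stationary phase gives $\|(1-\Delta_T)(\phi\Psi_T)\|_2\lesssim(RT)^{-1}$. These frequencies are lacunary. By \eqref{block} and the Littlewood--Paley inequality in $\tau$, the function $\Psi=\sum_T\phi\Psi_T$ satisfies
\begin{equation}\label{total}
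\Psi=\Psi'+\Psi'',\qquad\|\Psi'\|_4\lesssim1,\qquad\|\Psi''\|_2\lesssim e^{-cT_0},
\end{equation}
where $\Psi'=\sum\Delta_T(\phi\Psi_T')$.

\emph{Step 4: Conclusion.} For $i=0,1$, let $K_i(\tau)$ be the kernel of $R^{-d/q}T_{R'}[g_i]$ when $\tau\in\operatorname{supp}\phi$, and zero otherwise. Each column is obtained by applying the operator to $Q_{R'}\delta_y$, whose $L^p$ norm is $O(R^{d/q})$. Also $T_{R'}[g_0]+T_{R'}[g_1]=m(P/R')$. So Proposition \ref{glue} and Lemma \ref{split} give
\[ \|K_1\|_1\lesssim\Mp(m)+\epsilon,\qquad\|K_1\|_2\lesssim\Lambda^{d\sigma}. \]
Expand in eigenfunctions and substitute $\lambda=e^{-\tau}\lambda_i/R$. The weight $w$ cancels, and we get the exact identity
\[ \langle K_1,\Psi\rangle=2\pi R^{2d\sigma}\int g_1\,\overline{\wh{\beta^3\nu}}. \]
Since $\|K_1\|_{4/3}^2\le\|K_1\|_1\|K_1\|_2$, it follows from \eqref{pairing} and \eqref{total} that
\[ 1\lesssim\epsilon+\Lambda^{d\sigma/2}(\Mp(m)+\epsilon)^{1/2}+\Lambda^{d\sigma}e^{-cT_0}. \]
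Here $\epsilon\lesssim\Mp(m)+e^{-\Lambda/2}$. Choose $\Lambda$ large, and then $T_0$ large. We conclude that $\Mp(m)$ is bounded below by a positive constant. This completes the proof of Theorem \ref{main}. \qed

\section{Appendix}

\begin{proof}[Proof of Theorem \ref{jacobi}]
Fix $x$ and $t\ge1$, and put $u_R=e^{itP}\chi(P/R)\delta_x$. The Euclidean multiplier $\chi(|\xi|)e^{iRt|\xi|}$ has norm $O((Rt)^\alpha)$. So \eqref{transf} implies
\begin{equation}\label{uR}
\|u_R\|_p\lesssim(Rt)^\alpha R^{d/q}=t^\alpha R^{(d+1)/2-1/p}.
\end{equation}
Consider a point which is not conjugate to $x$ along any geodesic of length $t$. Near it, the principal symbol of the wave group \cite{DG} gives, as $R\to\infty$,
\[ R^{-\frac{d+1}2}u_R=c\sum\nolimits_i\epsilon_iJ_i^{-1/2}\psi(R(t-r_i))+O_t(R^{-1}). \]
Here the $r_i$ are the finitely many branches of the length function, the $J_i$ are the corresponding Jacobians, $|\epsilon_i|=1$, and $\psi(s)=\int e^{is\lambda}\lambda^{(d-1)/2}\chi(\lambda)\,d\lambda$.

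By the area formula, this applies at $\exp_x(t\omega)$ for almost every $\omega$ with $J_t(x,\omega)\ne0$. Transversal intersections of sheets account for a null set of $\omega$. Distinct geodesics arrive with distinct directions. So for almost every such $\omega$, at most one other sheet passes through the endpoint, and it has the opposite orientation. Therefore
\[ R^{-\frac{d+1}2}u_R(\exp_x((t+s/R)\omega))\longrightarrow c\,\epsilon_1J_t(x,\omega)^{-1/2}\psi(-s)+c(\omega)\psi(s). \]
The two terms have disjoint Fourier supports, so the limit has norm $\gtrsim J_t^{-1/2}$ in $L^p(ds)$. On a compact set of such $\omega$, polar coordinates are at most two-to-one near radius $t$. By Fatou's lemma and \eqref{uR}, $\int J_t^{1-p/2}d\omega\lesssim t^{\alpha p}=t^{(d-1)(1-p/2)}$.
\end{proof}

\end{document}
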